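\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\prk}{\operatorname{prk}}

\title{Optimal strong approximation for forms of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a general system of $s$ integral forms of degree $k$ in $n\geq 2^{k+2}ks(s+1)$ variables. We prove that nonsingular local solutions of $F(x)=N$ can be approximated, modulo $m$ and to relative precision $r$, by an integral solution of size $R$ as soon as $R\geq C(m/r)^2$. This is best possible up to the value of $C$. For $k\geq3$ we also prove that almost all such approximation problems are soluble as soon as the expected number of solutions is large, which is again best possible. Thus the worst-case and the typical exponents of strong approximation are both determined exactly. For one quadratic form the worst-case exponent is due to Sardari.
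\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}
We start with a question in Diophantine approximation. Let $X\subset\mathbb{P}^{n-1}$ be a smooth variety over $\Q$, and fix a Riemannian metric on $X(\R)$. Let $\varrho_X(H)$ be the radius of the largest ball in $X(\R)$ that contains no rational point of height at most $H$. How fast does $\varrho_X(H)$ decay? For spheres, a theorem of Kleinbock and Merrill \cite{KM} gives $\varrho_X(H)\ll H^{-1/2}$. Huang, Schindler and Shute \cite{HSS} count rational points in shrinking neighbourhoods on smooth quadrics. In higher degree the circle method gives density when $n$ is large, but the order of $\varrho_X(H)$ appears to have been unknown. For a general complete intersection it does not depend on the degree.

\begin{cor}\label{rational}
Let $k\geq2$, $s\geq1$ and $n\geq2^{k+2}ks(s+1)$. There is a nonempty Zariski open set of systems of $s$ forms of degree $k$ in $n$ variables with the following property. If $X$ is cut out by an integral system in this set and $X(\Q)\neq\emptyset$, then
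\[
\varrho_X(H)\asymp H^{-1/2}\qquad(H\to\infty).
\]
\end{cor}

The open set is explicit. Let $F=(F_1,\dots,F_s)$ be integral forms of degree $k\geq2$ in $n$ variables, and write $\partial_u$ for the derivative in the direction $u$. For $b\in\mathbb{C}^s$ and $u_1,\dots,u_{k-2}\in\mathbb{C}^n$, let
\[
M(b;u_1,\dots,u_{k-2})
\]
be the Hessian matrix of the quadratic form $\partial_{u_1}\cdots\partial_{u_{k-2}}(b\cdot F)$. The \emph{polar rank} $\prk(F)$ is the least rank of this matrix over all nonzero $b,u_1,\dots,u_{k-2}$. For one quadratic form it is the usual rank. We assume throughout that
\begin{equation}\label{hyp}
\prk(F)\geq\rho:=2^{k+1}ks(s+1).
\end{equation}
By Lemma~\ref{generic}, this holds for a general system in $n\geq2\rho$ variables. For comparison, Birch's theorem on the Hasse principle \cite{Birch} asks that the codimension of a singular locus exceed $2^{k-1}(k-1)s(s+1)$.

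We write $|\cdot|$ for the supremum norm and $J(x)$ for the $s\times n$ Jacobian matrix of $F$. If $x$ has integral or $p$-adic integral coordinates, $D(x)$ is the greatest common divisor of the $s\times s$ minors of $J(x)$. Fix a compact set $\Omega\subset\R^n$ on which $J$ has rank $s$, and an integer $\Delta\geq1$. Given $N\in\Z^s$ and $R\geq1$, put
\[
V=\{\xi\in\R^n:F(R\xi)=N\}.
\]
We call a residue class $\lambda\in(\Z/m\Z)^n$ \emph{admissible} if for every prime $p$ there is $x_p\in\Z_p^n$ with
\[
F(x_p)=N,\qquad x_p\equiv\lambda\pmod{m\Z_p},\qquad D(x_p)\mid\Delta .
\]
If $F$ is one nonsingular form, or if $N=0$ and $F$ defines a smooth complete intersection, then by the Nullstellensatz a single $\Delta$ serves for all primitive local solutions. For $\xi\in V\cap\Omega$ and $0<r\leq1$, let
\[
\mathcal{B}(\xi,r;\lambda,m)=\{x\in\Z^n:\ F(x)=N,\ \ x\equiv\lambda\ (\mathrm{mod}\ m),\ \ |x/R-\xi|\leq r\}
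\]
be the set of solutions in the corresponding adelic ball. Here is the qualitative form of the main theorem.

\begin{thm}\label{main}
There is a constant $C=C(F,\Omega,\Delta)$ such that $\mathcal{B}(\xi,r;\lambda,m)$ is nonempty whenever $\xi\in V\cap\Omega$, the class $\lambda$ is admissible, and
\[
R\geq C\,(m/r)^2 .
\]
\end{thm}

For one form and $N=R^k$, the condition reads $N\gg(m/r)^{2k}$. Sardari \cite{Sardari} proved that $N\gg_\delta(m/r)^{4+\delta}$ suffices for a quadratic form in at least five variables, and that the exponent $4$ is optimal. Theorem~\ref{main} extends this to every degree and to systems. For one quadratic form it needs $32$ variables, but it removes the $\delta$. It also applies to the representation of forms by forms. Indeed, if $A$ is a nondegenerate symmetric $d\times d$ matrix and $X$ is an unknown $d\times t$ matrix, then $X^TAX$ is a system of $s=t(t+1)/2$ quadrics of polar rank at least $d$.

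Next we give the quantitative form. Fix $0<r_0\leq1$ such that $J$ has rank $s$ on the closed $2r_0$-neighbourhood $\Omega'$ of $\Omega$. Let $\omega$ be the Leray measure on $V\cap\Omega'$, defined by $du=d\omega\,dF$. Put
\[
\fS=\prod_p\sigma_p,\qquad
\sigma_p=\lim_{l\to\infty}\frac{\#\{y \bmod p^l:F(\lambda+my)\equiv N \bmod mp^l\}}{p^{l(n-s)}} .
\]
The expected number of solutions in the ball has order
\[
\cE=(r/m)^{n-s}R^{n-ks}.
\]

\begin{thm}\label{strong}
Fix a smooth function $w\geq0$ supported in $[-1,1]^n$ with $w(0)>0$. Let $\xi\in V\cap\Omega$, let $\lambda$ be admissible, and suppose that $r\leq r_0$ and $R\geq C(m/r)^2$. Then
\begin{multline*}
\sum_{x\in\mathcal{B}(\xi,r;\lambda,m)}w\Big(\frac{x/R-\xi}{r}\Big)\\
=\fS\,m^{s-n}R^{n-ks}\int_Vw\Big(\frac{u-\xi}{r}\Big)d\omega(u)
+O\Big(\cE\Big(\frac{m^2}{r^2R}\Big)^{\delta}\Big),
\end{multline*}
where $\delta^{-1}=2^{k+1}(s+1)$. The main term is $\asymp\cE$. The constants depend only on $F,\Omega,\Delta,w$.
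\end{thm}

The following theorem shows that only the constant $C$ can be improved.

\begin{thm}\label{holes}
Let $x_1\in\Z^n$ be an interior point of $\Omega$. Suppose that $N=R^kF(x_1)$, and that for each $p\mid m$ we have $N=t_p^kF(x_1)$ with $t_p\in\Z_p^\times$. Let $\lambda\equiv t_px_1\pmod{m\Z_p}$ for these $p$. There is $c=c(F,\Omega,x_1)>0$ such that, if $r\leq c$ and $R\leq c\,(m/r)^2$, then $\mathcal{B}(\xi,r;\lambda,m)$ is empty for some $\xi\in V\cap\Omega$.
\end{thm}

If $N=0$ and $x_1$ is a zero of $F$, this applies to every $R$ and $m$, and $\lambda=x_1$ is admissible with $\Delta=D(x_1)$. If $s=m=1$, it applies to all large $N$ with the sign of $F(x_1)$.

In particular, let $F$ be one nonsingular form, and let $N\to\infty$ through integers that are primitively represented over every $\Z_p$. A fixed cap on $F=1$ then contains $\asymp N^{(n-k)/k}$ points $x/N^{1/k}$ with $F(x)=N$, and the largest hole in the cap has radius $\asymp N^{-1/2k}$. So the covering exponent, in the sense of Sarnak \cite{Sarnak}, equals
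\[
\frac{2(n-k)}{n-1}.
\]
For $k=2$ this is the value $2-\frac2{n-1}$ found in \cite{Sardari}.

Our last theorem shows that empty balls are rare, down to the smallest possible scale.

\begin{thm}\label{almost}
Let $k\geq3$. For all $N$, $R$, $m$ and $0<r\leq1$ we have
\[
\sum_{\lambda\ \mathrm{admissible}}\omega\{\xi\in V\cap\Omega:\mathcal{B}(\xi,r;\lambda,m)=\emptyset\}\ll m^{n-s}\,\cE^{-1/(2n^2)}.
\]
The same sum with ``$\neq\emptyset$'' in place of ``$=\emptyset$'' is $O(m^{n-s}\cE)$.
\end{thm}

If there is an admissible class modulo $m$, then there are $\asymp m^{n-s}$ of them (Lemma~\ref{classes}). Hence, when $\omega(V\cap\Omega)\gg1$, almost every ball contains a solution if $\cE\to\infty$, and almost none does if $\cE\to0$. The threshold is therefore
\[
R\asymp(m/r)^{\frac{n-s}{n-ks}}\quad\text{for a typical ball},\qquad R\asymp(m/r)^2\quad\text{for the worst ball}.
\]

\begin{rem}
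Hypothesis \eqref{hyp} cannot be replaced by nonsingularity, however large $n$ is. Take $F=x_1^k+\dots+x_n^k$ with $k\geq3$ and $n\geq4k$, so that there is no local obstruction. Let $N=R^k$ be the integer nearest to $(t+\frac12)^k$, where $t$ is a large integer. A solution with $|x/R-(1,0,\dots,0)|\leq r$ has $|x_1-R|\ll r^kR$. So there is none unless $R\gg r^{-k}$.
\end{rem}

\begin{rem}
Our method needs many variables. It does not address the conjecture of \cite{Sardari} on quadratic forms in four variables.
\end{rem}

\subsection{Earlier work and techniques}
The square-root scale first appeared in Waring's problem with almost equal summands. Wright \cite{Wright} found holes of radius $R^{1/2}$ around the diagonal point of $x_1^k+\dots+x_n^k=N$, and Daemen \cite{Daemen} obtained solutions at essentially this distance from that point. For general systems, van Ittersum \cite{vI} made Birch's theorem effective in the coefficients, with exponents that grow exponentially with $n$.

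The distinction between typical and worst-case exponents is taken from Sarnak's letter \cite{Sarnak}. On homogeneous spaces it has been studied with automorphic forms; see \cite{GGN}. For $SL_n(\Z)\to SL_n(\Z/q\Z)$, the typical exponent was found for squarefree $q$ in \cite{AB,JK}, and the worst-case exponent $2$ in \cite{KV}. A general hypersurface of degree at least three has no transitive group of symmetries, so those tools are not available here. Neither is the explicit evaluation of Gauss sums used in \cite{Sardari}.

We use the circle method. Put $K=m/r$ and $Y=R/K$. After the substitution $x=x_0+my$ we must solve $f(y)=0$ with $|y|\ll Y$, where the part of $f$ of degree $j$ has coefficients of size $m^{j-1}R^{k-j}$. Weyl's inequality sees only the leading part of $f$. It leaves a set of frequencies that is too large by a factor $K^{(k-1)s}$.

We recover this factor one degree at a time. To a frequency $\alpha$ we attach heights $H_k\leq\dots\leq H_2$, one for each degree, which combine the real place with the primes dividing $m$. Consecutive heights differ by a factor of at most $K$. Since $K$ is smaller than $Y$, at each degree a condition modulo $1$ splits into an exact congruence and a real inequality. The polar rank controls both at once. The linear term is then handled by counting lattice points in a thin tube, and it is here that the threshold $R=K^2$ is forced. For Theorem~\ref{almost} we apply the same differencing lemma to a variance.

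Several ingredients have precedents. Descending through the degrees, with a shift divisible by the previous denominator, is a device of Browning and Heath-Brown \cite{BHB} for systems of forms of different degrees. Van der Corput differencing was used in this setting by Heath-Brown \cite{HB} and by Browning and Prendiville \cite{BP}. Hypothesis \eqref{hyp} is close in spirit to the condition of general position of Rydin Myerson \cite{Myerson}. The count in the tube is the analogue of Sardari's count of exceptional vectors, and Section~\ref{srepel} adapts the argument of Wright and Sardari.

\subsection*{Notation}
We write $e(t)=e^{2\pi it}$, and $\|\cdot\|$ is the distance to the nearest integral vector. Implied constants may depend on $F,\Omega,\Delta$ and on fixed weights. The letters $c$ and $C$ denote sufficiently small and sufficiently large constants of this kind, not always the same. A \emph{bump} is a smooth function on $\R^n$ that is supported in $|t|\ll1$ and whose derivatives of each order are $O(1)$. We put
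\[
\kappa=\rho-s,\qquad E=(s+1)2^k,\qquad\text{so that}\quad\kappa/E=2ks-s/E .
\]

\section{Balls without integral points}\label{srepel}

\begin{proof}[Proof of Theorem~\ref{holes}]
Let $v=\nabla F_1(x_1)\in\Z^n$. Suppose that $F(x)=N$ and $x\equiv\lambda\pmod m$. For $p\mid m$ write $x=t_px_1+mz$ with $z\in\Z_p^n$. Then
\[
0=F_1(x)-F_1(t_px_1)\equiv m\,t_p^{k-1}\,v\cdot z\pmod{m^2\Z_p}.
\]
Hence $v\cdot x$ lies in a fixed residue class $\ell$ modulo $m^2$.

The Hessian of $F_1$ at $x_1$ has rank at least $\rho>2s$. So it does not vanish on the tangent space of $V$ at $x_1$, which has codimension $s$. Since $F_1$ is constant on $V$, Taylor's formula gives a smooth curve $u(\tau)$ in $V$ with $u(0)=x_1$ and
\begin{equation}\label{curve}
v\cdot(u(\tau)-x_1)=a\tau^2+O(\tau^3),\qquad a\neq0 .
\end{equation}
If $\xi=u(\tau)$ and $u\in V$ satisfies $|u-\xi|\leq r$, then $\nabla F_1(\xi)\cdot(u-\xi)\ll r^2$. Therefore
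\begin{equation}\label{vary}
v\cdot(u-\xi)\ll|\tau|r+r^2 .
\end{equation}

Put $\tau_0=c_1\min(1,m/\sqrt R)$, with $c_1$ small. For $0\leq\tau\leq\tau_0$, the numbers $Rv\cdot u(\tau)$ fill an interval of length $\asymp R\tau_0^2\ll m^2$. Choose $\xi=u(\tau)$ so that $Rv\cdot\xi$ has distance $\gg R\tau_0^2$ from $\ell+m^2\Z$. The hypotheses make $r/\tau_0$ small. By \eqref{vary}, no $u\in V$ with $|u-\xi|\leq r$ has $Rv\cdot u\in\ell+m^2\Z$. So the ball is empty.
\end{proof}

\section{The polar rank}

\begin{lem}\label{generic}
If $n\geq2\rho$, the systems that satisfy \eqref{hyp} form a nonempty Zariski open set.
\end{lem}

\begin{proof}
The parameters $(b;u_1,\dots,u_{k-2})$ run over a product of projective spaces of dimension $s-1+(k-2)(n-1)$. So the failure of \eqref{hyp} is a closed condition. For $u\neq0$, the operator $\partial_u$ maps the forms of any positive degree onto the forms of one degree less. Hence, for fixed parameters, $F\mapsto M(b;u_1,\dots,u_{k-2})$ is a linear map onto the symmetric matrices. The symmetric matrices of rank less than $\rho$ have codimension $\binom{n-\rho+2}{2}\geq n^2/8$. This exceeds the dimension of the space of parameters.
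\end{proof}

\begin{lem}\label{uniform}
\textup{(a)} For real $b,u_1,\dots,u_{k-2}$, the matrix $M(b;u_1,\dots,u_{k-2})$ has $\rho$ singular values that are $\gg|b|\prod|u_i|$.

\textup{(b)} Let $u_1,\dots,u_{k-2}\in\Z^n$ be primitive, let $g\geq1$, and let $b\in\Z^s$ have $\gcd(b,g)=1$. Then the lattice of $h\in\Z^n$ with $M(b;u_1,\dots,u_{k-2})h\equiv0\pmod g$ has index $\gg g^\rho$.
\end{lem}

\begin{proof}
Part (a) follows from multilinearity and compactness. For (b), the $\rho\times\rho$ minors of $M$ vanish simultaneously only where one of the vectors $b,u_i$ is zero. By the Nullstellensatz there are positive integers $\Delta_0,t$ with the following property. If $z$ is a product of one coordinate from each of these vectors, then $\Delta_0z^t$ lies in the ideal generated over $\Z$ by the minors. For each $p\mid g$, some such $z$ is a $p$-adic unit. So the product of the first $\rho$ elementary divisors of $M$ divides $\Delta_0$ in $\Z_p$, and the index is at least $g^\rho/\Delta_0$.
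\end{proof}

\begin{lem}\label{lattice}
Let $g\Z^n\subset\Lambda\subset\Z^n$ be a lattice of index $\gg g^t$, where $0\leq t\leq n$. Let $B,W\geq1$. A box centred at $0$, in any orientation, with $n-t$ sides $O(B)$ and $t$ sides $O(B/W)$, contains
\[
\ll B^n\Big(\frac1B+\frac1{gW}\Big)^t
\]
points of $\Lambda$.
\end{lem}

\begin{proof}
The lattice has a fundamental domain of diameter $O(g)$. If $B/W\geq g$, comparing volumes gives the bound $B^n(gW)^{-t}$. If $B/W<g\leq B$, enlarge the box by replacing $W$ with $B/g$. This gives $B^{n-t}$.

Finally let $B=g^\vartheta$ with $0\leq\vartheta<1$. The successive minima $\nu_i$ of $\Lambda$ lie in $[1,g]$, and their product is $\gg g^t$. For $1\leq\nu\leq g$ we have $\max(1,B/\nu)\leq B\nu^{-\vartheta}$. So the number of points is
\[
\ll\prod_i\max(1,B/\nu_i)\ll B^ng^{-t\vartheta}=B^{n-t}.\qedhere
\]
\end{proof}

\section{A differencing lemma}

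In this section we extract Diophantine information from one homogeneous part of a phase, when the parts of higher degree are already under control.

Let $2\leq j\leq k$, and let $u_1,\dots,u_{k-j}\in\Z^n$ be nonzero. Let
\[
\Phi=\iota^{-1}\partial_{u_1}\cdots\partial_{u_{k-j}}F,\qquad L=\prod_i|u_i|,\qquad d_u=\prod_i\gcd(u_i),
\]
where $\iota\leq k!$ is a positive integer for which $\Phi$ has integral coefficients. Let $Y,A\geq1$, let $q$ be a positive integer, and put $H=qA$. Consider a phase
\[
\varphi(y)=\theta\cdot\Phi(y)+\varphi_0(y)+\varphi_1(y)+\varphi_2(y),\qquad\theta\in\R^s .
\]
Here the $\varphi_i$ are real polynomials of degree at most $k$ such that
\begin{itemize}
\item $\varphi_0$ has degree less than $j$;
\item $q\varphi_1$ has integral coefficients;
\item the coefficients of $t\mapsto\varphi_2(Yt)$ are $O(A)$.
\end{itemize}

\begin{lem}\label{weyl}
Let $w$ be a bump, let $Z\geq1$, and put $U=Z^{2^j-2}$. Suppose that $UH\leq cY$ and
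\[
\Big|\sum_{y\in\Z^n}w(y/Y)e(\varphi(y))\Big|\geq Y^nZ^{-\kappa}.
\]

\textup{(a)} Let $q\theta=b/g+\beta$ with $b\in\Z^s$ and $\gcd(b,g)=1$, and put $d_0=\gcd(g,d_u)$. If
\begin{equation}\label{nowrap}
g\leq cY,\qquad d_0U\leq cY,\qquad g|\beta|LU\leq c,
\end{equation}
then
\[
g\big(1+|\beta|LY^j/H\big)\ll d_0U .
\]

\textup{(b)} If $(LU)^s/Y$ is sufficiently small, then $q\theta$ has a representation that satisfies \eqref{nowrap}.
\end{lem}

\begin{proof}
We use van der Corput's inequality in the following form. Suppose that $|\sum w(y/Y)e(\psi(y))|\geq\eta Y^n$, that $B\geq1$, and that $q'$ is a positive integer with $q'B\leq Y$. Averaging over the shifts $q'h$ and applying Cauchy's inequality gives
\begin{equation}\label{vdc}
\sum_{|h|\leq B}\Big|\sum_yw_h(y/Y)e\big(\psi(y+q'h)-\psi(y)\big)\Big|\gg\eta^2B^nY^n,
\end{equation}
where $w_h(t)=w(t+q'h/Y)\overline{w(t)}$ is again a bump.

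Let $C_0$ be a large constant, and put $U_i=C_0Z^{2^i}$. Take any $B_1,\dots,B_{j-1}$ with
\[
U_1\leq B_1\leq Y/H,\qquad U_i\leq B_i\leq Y\quad(2\leq i\leq j-1).
\]
These ranges are nonempty because $UH\leq cY$. We apply \eqref{vdc} $j-1$ times, with $B=B_i$ at step $i$. We take $q'=q$ at the first step and $q'=1$ afterwards.

At each step $i\leq j-2$ we keep a single shift $h_i$. The number of $|h|\leq B_i$ for which $h=0$ or $|h|/\gcd(h)<B_i/U_i$ is
\[
\ll1+\sum_{d\geq1}B_i^n\min(U_i^{-n},d^{-n})\ll B_i^nU_i^{1-n}\leq C_0^{-1}B_i^nZ^{-2^i\kappa},
\]
since $\kappa\leq n-1$. We may therefore choose $h_i\neq0$ so that the differenced sum is $\gg Y^nZ^{-2^i\kappa}$ and
\begin{equation}\label{good}
|h_i|/\gcd(h_i)\geq B_i/U_i .
\end{equation}

At the last step write $B=B_{j-1}$ and $h=h_{j-1}$. For $z\in\mathbb{C}^s$ put
\[
M_z=\iota^{-1}M(z;u_1,\dots,u_{k-j},h_1,\dots,h_{j-2}).
\]
This matrix is integral when $z$ is. After the $j-1$ differences, $\varphi_0$ has become constant and $\varphi_1$ has become integer valued. Since $AqB_1/Y\leq1$, the polynomial $\varphi_2$ has become a function of $y/Y$ with bounded derivatives, and we absorb it into the bump. The term $\theta\cdot\Phi$ has become $y\cdot M_{q\theta}h$ plus a constant. Poisson summation in $y$ now gives
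\[
\sum_{|h|\leq B}\big(1+Y\|M_{q\theta}h\|\big)^{-n-1}\gg B^nZ^{-2^{j-1}\kappa}.
\]
Divide $(\R/\Z)^n$ into cubes of side $1/\lceil Y\rceil$, and take differences of vectors $h$ whose images lie in the same cube. We obtain
\begin{equation}\label{many}
\#\{|h|\leq2B:\|M_{q\theta}h\|\leq1/Y\}\gg B^nZ^{-2^{j-1}\kappa}.
\end{equation}
The implied constant does not depend on $C_0$.

\smallskip
\emph{Proof of} (b). Take $B_i=U_i$ for all $i$, so that $\prod B_i\asymp U$. Consider the $s\times n$ matrix of the linear map $z\mapsto M_zh$. It has rank less than $s$ only if $M_zh=0$ for some $z\neq0$. By \eqref{hyp}, such $h$ form an algebraic set of bounded degree and of dimension at most $n-\rho+s-1=n-\kappa-1$. This set contains $O(B^{n-\kappa-1})$ integral points with $|h|\leq2B$. If $C_0$ is large, \eqref{many} counts some $h$ outside it.

We thus obtain a nonsingular integral $s\times s$ matrix $\Psi$, with entries $O(LU)$, such that $\|q\theta\Psi\|\leq1/Y$. By Cramer's rule, $q\theta=b/g+\beta$ with
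\[
g\ll(LU)^s,\qquad g|\beta|\ll(LU)^{s-1}/Y .
\]
Cancelling $\gcd(b,g)$ preserves these bounds. As $d_0\leq L$, they imply \eqref{nowrap}.

\smallskip
\emph{Proof of} (a). Let $c_1$ be a small constant, and put
\[
P=\min\Big(\frac{Y^{j-1}}H,\ \frac{c_1}{g|\beta|L}\Big).
\]
Our hypotheses give $P\geq\prod U_i$, so we may choose the $B_i$ with $\prod B_i=P$. For $|h|\leq2B$ we have $|M_\beta h|\ll c_1/g$, and also $1/Y\leq c/g$. Hence each $h$ counted in \eqref{many} has $\|M_bh/g\|<1/g$. It follows that
\begin{equation}\label{split}
M_bh\equiv0\pmod g,\qquad|M_\beta h|\leq1/Y .
\end{equation}

Put $d=\prod_{i\leq j-2}\gcd(h_i)$ and $U'=\prod_{i\leq j-2}U_i$. By \eqref{good},
\[
\prod_{i\leq j-2}|h_i|\geq\frac{dP}{BU'},\qquad d\leq U' .
\]
Let $g'=g/\gcd(g,dd_u)$, so that $g'\geq g/(dd_0)$. Remove the common factors from the vectors $u_i$ and $h_i$. Then Lemma~\ref{uniform}(b) shows that the congruence in \eqref{split} confines $h$ to a lattice that contains $g'\Z^n$ and has index $\gg g'^\rho$. By Lemma~\ref{uniform}(a), the inequality in \eqref{split} confines $h$ to a box with $n-\rho$ sides $O(B)$ and $\rho$ sides $O(B/W)$, where
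\[
W=1+|\beta|LPYd/U' .
\]
Lemma~\ref{lattice} and \eqref{many} give
\[
Z^{-2^{j-1}\kappa}\ll\Big(\frac1B+\frac1{g'W}\Big)^\rho .
\]
Since $\kappa\leq\rho$ and $B\geq C_0Z^{2^{j-1}}$ with $C_0$ large, we deduce that $g'W\ll Z^{2^{j-1}}$. On the other hand $g'W\geq g(1+|\beta|LPY)/(d_0U')$, and $U'\ll Z^{2^{j-1}-2}$. Therefore
\[
g(1+|\beta|LPY)\ll d_0U .
\]
If $P=c_1/(g|\beta|L)$, this gives $Y\ll d_0U$, contrary to \eqref{nowrap}. So $P=Y^{j-1}/H$, which proves (a).
\end{proof}

\section{The exponential sum $S(\alpha)$}

From now on $r\leq r_0$ and
\[
K=m/r,\qquad Y=R/K,\qquad\mu=(R^{k-1}Y)^{-s},\qquad\text{so that}\quad\cE=Y^n\mu .
\]
Given $x_0\in\Z^n$ with $x_0/R\in\Omega'$ and a bump $w_0$, put
\[
f(y)=\frac{F(x_0+my)-N}m,\qquad S(\alpha)=\sum_{y\in\Z^n}w_0(y/Y)e(\alpha\cdot f(y)).
\]
For $1\leq j\leq k$, the part of $f$ of degree $j$ is
\[
f_j(y)=m^{j-1}\,\partial_{x_0}^{k-j}F(y)/(k-j)!\,.
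\]
Its coefficients are integers divisible by $m^{j-1}$, of size $O(m^{j-1}R^{k-j})$. Note that $|S(\alpha)|$ does not depend on $N$.

Let $\fM(W)$ be the set of $\alpha\in(\R/\Z)^s$ of the form $a/q+\beta$, with $\gcd(a,q)=1$ and
\[
q\,(1+|\beta|R^{k-1}Y)\leq W .
\]
Its measure is $O(W^{s+1}\mu)$.

We call $x_0$ \emph{regular} if $D(x_0)$ divides $\Delta$ in $\Z_p$ for every $p\mid m$. An admissible class has a regular representative within $m\Delta$ of any given point of $\R^n$. Indeed, it suffices to take $x_0\equiv x_p\pmod{m\Delta\Z_p}$ for all $p\mid m$.

\begin{prop}\label{inverse}
Let $x_0$ be regular and $Y\geq CK$. Suppose that $Z\geq1$ and $|S(\alpha)|\geq Y^nZ^{-\kappa}$.

\textup{(i)} If $Z^E\leq cY$, then $\alpha$ lies in a set, independent of $\alpha$, of measure $O(Z^{(2s+1)2^{k+1}}\mu)$.

\textup{(ii)} If $Z^E\leq cY/K$, then $\alpha\in\fM(CZ^{2^{k+1}})$.
\end{prop}

\begin{proof}
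In both cases $Z^E\leq cY$. Note that $E\geq2^{k+1}$ and $E\geq s2^k$.

\smallskip
\emph{Degree $k$.} Apply both parts of Lemma~\ref{weyl} with $j=k$, $\theta=m^{k-1}\alpha$ and $q=A=L=1$. They give a rational approximation to $m^{k-1}\alpha$. Dividing by $m^{k-1}$, we write it as $\alpha=a/q_1+\beta$ with $\gcd(a,q_1)=1$. For $1\leq j\leq k$, let $q_j$ be the denominator of $m^{j-1}a/q_1$, and put
\[
A_j=1+|\beta|m^{j-1}R^{k-j}Y^j,\qquad H_j=q_jA_j .
\]
The lemma says that $H_k\ll Z^{2^k-2}$. Moreover,
\begin{equation}\label{ratios}
q_j/q_{j+1}=\gcd(q_j,m),\qquad A_j-1=(A_{j+1}-1)/r .
\end{equation}

\emph{Degrees $k-1,\dots,2$.} We show by descending induction that
\begin{equation}\label{chain}
H_j\ll Z^{2^j-2}H_{j+1}\qquad(2\leq j\leq k-1).
\end{equation}
Apply Lemma~\ref{weyl}(a) with $u_i=x_0$, $\iota=(k-j)!$, $\theta=m^{j-1}\alpha$, $q=q_{j+1}$, $A=A_{j+1}$ and
\[
\varphi_1=\frac a{q_1}\cdot\sum_{i>j}f_i,\qquad\varphi_2=\beta\cdot\sum_{i>j}f_i .
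\]
Here $L\asymp R^{k-j}$. Since $\sum_{i=2}^k(2^i-2)\leq2^{k+1}-6$, the inductive hypothesis gives $UH_{j+1}\ll Z^{2^{k+1}}$. So the condition $UH\leq cY$ of the lemma holds.

We have $q\theta=b/g+\beta'$, where $g=q_j/q_{j+1}$ divides $m$ and $\beta'=q_{j+1}m^{j-1}\beta$. By \eqref{ratios},
\[
|\beta'|LY^j/H_{j+1}\asymp(A_j-1)/A_{j+1}\leq1/r .
\]
Hence $g\leq K$, and $g|\beta'|LU\ll KUH_{j+1}/Y^2$. Also $d_0\ll1$, because $x_0$ is regular and $\gcd(x_0)$ divides $D(x_0)$. Thus \eqref{nowrap} holds. The lemma gives $gA_j/A_{j+1}\ll U$, which is \eqref{chain}. In particular,
\begin{equation}\label{H2}
ZH_2\ll Z^{2^{k+1}} .
\end{equation}

\emph{Degree $1$.} Put $q=q_2$ and $J=J(x_0)$. On a progression $y=y_0+qz$, the phase $\alpha\cdot f(y)$ is congruent modulo $1$ to
\[
\text{constant}+q\alpha Jz+\beta\cdot\sum_{i\geq2}f_i(y).
\]
The product of $w_0(y/Y)$ and the exponential of the last term has derivatives of order $l$ in $z$ that are $O((H_2/Y)^l)$. As $H_2\leq Y$, Poisson summation in $z$ gives
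\[
S(\alpha)\ll Y^n\big(1+\|q\alpha J\|\,Y/H_2\big)^{-\kappa}.
\]
So $\|q\alpha J\|\ll ZH_2/Y$. Put $T=CZ^{2^{k+1}}$, which we may assume is at most $Y$. By \eqref{H2},
\[
q\leq T,\qquad q\alpha=\frac bm+\gamma,\qquad|\gamma|\leq\frac T{mR^{k-2}Y^2},\qquad\|q\alpha J\|\leq\frac TY,
\]
where $b\in\Z^s$ and $\gamma=q\beta$. Let $\Lambda=\Z^sJ+m\Z^n$. There is then $\ell\in\Lambda$ with
\begin{equation}\label{tube}
\ell\equiv bJ\pmod m,\qquad|\ell+m\gamma J|\leq mT/Y,\qquad|m\gamma J|\ll TK/Y .
\end{equation}
We record two facts. First, $bJ\equiv0\pmod m$ implies $\Delta b\equiv0\pmod m$, by Cramer's rule and the regularity of $x_0$. Second, $|\gamma J|\asymp|\gamma|R^{k-1}$, since $x_0/R\in\Omega'$.

In case (ii) the number $TK/Y$ is small, so \eqref{tube} forces $\ell=0$. Then the denominator of $b/(qm)$ divides $\Delta q$, and $|\gamma|R^{k-1}Y\ll T$. Therefore $\alpha\in\fM(CT)$.

In case (i), put $B=\max(1,mT/Y)$, so that $B\leq m$. The lattice $\Lambda$ has index at least $m^{n-s}$ in $\Z^n$. By Lemma~\ref{lattice}, applied to differences, a cube of side $O(B)$ contains $O(B^s)$ of its points. By \eqref{tube}, $\ell$ lies within $B$ of an $s$-dimensional disc of radius $O(TK/Y)$ in the row space of $J$. Cover this region by cubes of side $B$. The number of possible $\ell$ is
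\[
\ll(B+TK/Y)^s\ll T^s .
\]
Given $q$ and $\ell$, there are $O(q^s)$ choices for $b$ modulo $qm$, and $\gamma$ lies in a cube of side $O(T/(R^{k-1}Y))$. The resulting $\alpha=(b/m+\gamma)/q$ fill a set of measure $O(T^s\mu)$. Summing over $\ell$ and over $q\leq T$ gives $O(T^{2s+1}\mu)$.
\end{proof}

The proposition also bounds the complete sums
\[
G(a,q)=q^{-n}\sum_{y\bmod q}e\Big(\frac{a\cdot(F(\lambda+my)-N)}{qm}\Big),\qquad\gcd(a,q)=1 .
\]

\begin{cor}\label{complete}
If $\lambda$ is admissible, or if $m=1$, then $G(a,q)\ll q^{-s-5/2}$, uniformly in $m$, $\lambda$ and $N$.
\end{cor}

\begin{proof}
Fix $a,q,m,\lambda$ with $G(a,q)\neq0$. Take $r=r_0$, a point $\xi\in\Omega$, and a fixed bump $w_0$ of integral $1$. Let $R\to\infty$, and let $x_0\equiv\lambda$ be regular and within $m\Delta$ of $R\xi$. Then $Y^{-n}|S(a/q)|\to|G(a,q)|$. Define $Z$ by $Z^{-\kappa}=\frac12|G(a,q)|$. By Proposition~\ref{inverse}(ii), $a/q$ is arbitrarily close to fractions of denominator $O(Z^{2^{k+1}})$. Hence $q\ll Z^{2^{k+1}}$. Finally, $\kappa/2^{k+1}\geq s+5/2$.
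\end{proof}

\section{The main theorem}

We first treat the major arcs. The next lemma requires no relation between $K$ and $Y$.

\begin{lem}\label{major}
Let $\lambda$ be admissible and $x_0\equiv\lambda\pmod m$. Suppose that $(x_0+mYt)/R\in\Omega'$ on the support of $w_0$. If $Y\geq C$ and $1\leq W\leq Y^{1/2}$, then
\[
\int_{\fM(W)}S(\alpha)\,d\alpha=\fS\,m^{s-n}R^{n-ks}\int_Vw_0\Big(\frac{Ru-x_0}{mY}\Big)d\omega(u)+O(\cE/W).
\]
Moreover, $\fS\asymp1$.
\end{lem}

\begin{proof}
The arcs are disjoint, since $2W^2<R^{k-1}Y$. Put
\[
I(\beta)=\int_{\R^n}w_0(t)e(\beta\cdot f(Yt))\,dt .
\]
The gradient of the phase has size $\asymp|\beta|R^{k-1}Y$, and its higher derivatives are $O(|\beta|R^{k-1}Y)$. So for every $l$,
\begin{equation}\label{decay}
I(\beta)\ll_l(1+|\beta|R^{k-1}Y)^{-l}.
\end{equation}
Let $a/q+\beta\in\fM(W)$, and apply Poisson summation modulo $q$. Because $W\leq Y^{1/2}$, integration by parts shows that the nonzero frequencies are negligible. Thus
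\[
S(a/q+\beta)=Y^nG(a,q)I(\beta)+O_l(Y^{n-l}).
\]
We integrate over the arcs, and then extend the ranges of $\beta$ and $q$. By \eqref{decay} and Corollary~\ref{complete}, the error is
\[
\ll\cE\Big(\sum_{q\leq W}q^{-5/2}\frac qW+\sum_{q>W}q^{-5/2}+\frac1W\Big)\ll\frac{\cE}W .
\]
By multiplicativity and orthogonality, $\sum_q\sum_aG(a,q)=\fS$. By Fourier inversion, $Y^n\int I(\beta)\,d\beta$ is the real factor in the statement.

Corollary~\ref{complete} gives $\sigma_p=1+O(p^{-5/2})$. For each of the boundedly many $p$ for which this does not give $\sigma_p\geq\frac12$, use the zero $(x_p-x_0)/m$ of $f$ in $\Z_p^n$. The Jacobian matrix of $f$ there is $J(x_p)$, and $D(x_p)\mid\Delta$. Hence $\sigma_p\gg1$ by Hensel's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{strong}]
The hypothesis says that $Y\geq CK$. Choose a regular $x_0\equiv\lambda$ within $m\Delta$ of $R\xi$. Choose the bump $w_0$ so that $w_0(y/Y)=w((x/R-\xi)/r)$ for $x=x_0+my$. The sum in the theorem is then the integral of $S(\alpha)$ over $(\R/\Z)^s$.

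Take $W=(Y/K)^{1/2}$. Lemma~\ref{major} gives the main term. It is $\asymp\cE$, since the real integral is $\asymp r^{n-s}$ by the implicit function theorem.

Let $\fm$ be the complement of $\fM(W)$, and put $Z_0=c(Y/K)^{1/2E}$. By Proposition~\ref{inverse}(ii), we have $|S(\alpha)|<Y^nZ_0^{-\kappa}$ on $\fm$. Divide $\fm$ dyadically according to the size of $|S(\alpha)|$. Use Proposition~\ref{inverse}(i) as long as $Z^E\leq cY$, and bound the measure of the remaining part by $1$. This gives
\[
\int_\fm|S(\alpha)|\,d\alpha\ll Y^n\mu\sum_{Z=2^iZ_0,\ i\geq0}Z^{(2s+1)2^{k+1}-\kappa}+Y^{n-\kappa/E}.
\]
We have $\kappa-(2s+1)2^{k+1}\geq2^{k+1}(2s^2-1)-s\geq1$, so the first term is $O(\cE/Z_0)$. For the second, $R\leq Y^2$ gives $\mu\geq Y^{-(2k-1)s}$, while $\kappa/E\geq(2k-1)s+\frac12$. So it is $O(\cE Y^{-1/2})$. The total error is $O(\cE(K/Y)^{1/2E})$, and $K/Y=m^2/(r^2R)$.
\end{proof}

Theorem~\ref{main} follows on replacing $r$ by $\min(r,r_0)$ and enlarging $C$.

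\begin{proof}[Proof of Corollary~\ref{rational}]
Take the open set of smooth complete intersections that satisfy \eqref{hyp}. Let $x_1\in\Z^n$ represent a rational point. For the upper bound, apply Theorem~\ref{main} with
\[
N=0,\quad m=1,\quad\Delta=D(x_1),\quad R=H/2,\quad\Omega=\{\xi:F(\xi)=0,\ |\xi|=1\}.
\]

For the lower bound we use the notation of Section~\ref{srepel}. Here $v\cdot x_1=0$ by Euler's identity. Take $\tau=c_1H^{-1/2}$ and $r=c_2\tau$, with $c_1,c_2$ small. By \eqref{curve} and \eqref{vary}, every $u\in V$ within $r$ of $u(\tau)$ has $|v\cdot u|\asymp\tau^2$. If an integral vector $x$ with $0<|x|\leq H$ were proportional to such a $u$, we would have $0<|v\cdot x|\ll H\tau^2=c_1^2$. This is impossible.
\end{proof}

\section{Almost all balls}

\begin{lem}\label{classes}
If there is an admissible class modulo $m$, then the number of admissible classes is $\asymp m^{n-s}$.
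\end{lem}

\begin{proof}
It suffices to count modulo each prime power $p^l$ exactly dividing $m$. By Corollary~\ref{complete} with $m=1$, the congruence $F(x)\equiv N\pmod p$ has $p^{n-s}(1+O(p^{-2}))$ solutions. For each $b\neq0$, the gradient of $b\cdot F$ has a derivative of rank at least $\rho$ at every $x\neq0$. So the locus where $J$ has rank less than $s$ has dimension at most $n-\rho+s-1$, and it has $O(p^{n-s-2})$ points modulo $p$. Hensel's lemma now gives $p^{l(n-s)}(1+O(p^{-2}))$ classes when $p$ is large. For each of the remaining primes it gives $\asymp p^{l(n-s)}$ classes, because $D(x_p)\mid\Delta$.
\end{proof}

Let $k\geq3$. For a bump $\chi$ and $h\in\Z^n$, put
\[
T_h(\gamma,\alpha)=\sum_{x\in\Z^n}\chi(x/R)\,e\Big(\gamma\cdot F(x)+\alpha\cdot\frac{F(x+mh)-F(x)}m\Big).
\]
For $h\neq0$ put $D_h=Y\gcd(h)/|h|$. Let $\fm$ be the complement of $\fM(W)$, where now $W=Y^{1/2}$.

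\begin{lem}\label{pairs}
We have $\int|T_0(\gamma,\alpha)|\,d\gamma\ll R^{n-ks}$. If $0<|h|\leq Y\leq R^{1/4s}$, then
\[
\int_\fm\int_{(\R/\Z)^s}|T_h(\gamma,\alpha)|\,d\gamma\,d\alpha\ll R^{n-ks}\mu\,D_h^{s+2}/W .
\]
\end{lem}

\begin{proof}
We may assume that $R$ is large. Suppose that $|T_h(\gamma,\alpha)|\geq R^nZ^{-\kappa}$, with $Z\geq1$ and $Z^E\leq cR$. We use Lemma~\ref{weyl} with $R$ in place of $Y$. Taking $j=k$ gives $\gamma=a/q+\beta$ with
\[
H:=q(1+|\beta|R^k)\ll Z^{2^k}.
\]
These $\gamma$ form a set of measure $O(Z^ER^{-ks})$. Since $\kappa\geq E+1$ and $\kappa/E\geq ks$, a dyadic decomposition proves the first claim.

Now let $h\neq0$. Apply the lemma again with $j=k-1$, $u_1=h$, $\theta=\alpha$, and with $\varphi_1+\varphi_2=\gamma\cdot F$. Here $L=|h|$ and $U\leq Z^{2^{k-1}}$. So $UH\ll Z^E$ and $(LU)^s\leq R^{3/4}$, and both parts of the lemma apply. We obtain $q\alpha=b/g+\beta'$ with
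\[
g\big(1+|\beta'||h|R^{k-1}/H\big)\ll\gcd(h)\,U .
\]
It follows that
\[
qg\big(1+|\beta'/q|R^{k-1}Y\big)\ll HUD_h\ll Z^{2^{k+1}}D_h .
\]
Hence $\alpha\in\fM(CZ^{2^{k+1}}D_h)$, a set of measure $O(Z^{2E}D_h^{s+1}\mu)$. If $\alpha\in\fm$, this also forces $Z^{2^{k+1}}\gg W/D_h$. Therefore the double integral is
\[
\ll R^{n-ks}\mu D_h^{s+1}\sum_ZZ^{3E-\kappa}+R^{n-\kappa/E},
\]
where $Z\geq1$ runs over the powers of $2$ with $Z^{2^{k+1}}\gg W/D_h$. As $k\geq3$, we have $\kappa-3E\geq2^{k+1}$. So the sum is $O(D_h/W)$. Finally,
\[
R^{n-\kappa/E}=R^{n-ks}\mu\cdot Y^sR^{-s+s/E}\leq R^{n-ks}\mu R^{-1/2}\leq R^{n-ks}\mu/W.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{almost}]
By the first part of Lemma~\ref{pairs}, there are $O(R^{n-ks})$ solutions with $x/R$ in a fixed bounded set. Each belongs to the ball for one $\lambda$ and for a set of $\xi$ of measure $O(r^{n-s})$. This proves the second assertion.

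For the first, we may assume that $r\leq r_0$ and, by Lemma~\ref{classes}, that $\cE$ is large. Then $Y$ is large, since $\cE\leq Y^n$. Let $\Sigma$ be the sum to be estimated. We shall prove that
\begin{equation}\label{goal}
\Sigma\ll m^{n-s}\big(\cE^{-1}+Y^{-1/2}\big)\qquad\text{if }Y\leq R^{1/4s}.
\end{equation}
In this range the bound is $O(m^{n-s}\cE^{-1/2n})$. If $Y>R^{1/4s}$, decrease $r$ until $Y=R^{1/4s}$, which can only increase $\Sigma$. The new value of $\cE$ is at least $R$, and the old one is at most $R^n$. So \eqref{goal} implies the theorem.

Fix a bump $w_0\geq0$ supported in $|t|\leq\frac12$, with $w_0\geq1$ on $|t|\leq\frac14$. For $x\in\Z^n$ put
\[
\psi(x)=\int_{\substack{\gamma\in(\R/\Z)^s\\ m\gamma\in\fm}}e\big(\gamma\cdot(F(x)-N)\big)\,d\gamma,\qquad
\Theta(x)=\sum_yw_0(y/Y)\psi(x+my).
\]
If $F(x)\equiv N\pmod m$, then $\Theta(x)=\int_\fm S(\alpha)\,d\alpha$, where $S$ is formed with $x_0=x$.

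Suppose that $\lambda$ is admissible and $\mathcal{B}(\xi,r;\lambda,m)$ is empty. There are $\gg Y^n$ vectors $x\equiv\lambda\pmod m$ with $|x/R-\xi|\leq r/8$. For each of them the integral of $S$ over the whole torus vanishes. By Lemma~\ref{major}, its integral over $\fM(W)$ is $\gg\cE$ in absolute value. Hence $|\Theta(x)|\gg\cE$. A given $x$ arises from one $\lambda$ and from a set of $\xi$ of measure $O(r^{n-s})$. Thus, for a fixed bump $\chi\geq0$ with $\chi\geq1$ on $\Omega'$,
\begin{equation}\label{cheb}
\Sigma\ll\frac{r^{n-s}}{Y^n\cE^2}\sum_x\chi(x/R)|\Theta(x)|^2 .
\end{equation}

Expand the square as a sum over $y$ and $y+h$, where $|h|\leq Y$, and replace $x$ by $x-my$. This replaces $\chi$ by a translate $\chi_y$, which is again a bump. By the definition of $\psi$,
\[
\Big|\sum_x\chi_y(x/R)\psi(x+mh)\overline{\psi(x)}\Big|\leq\int_\fm\int_{(\R/\Z)^s}|T_h(\gamma,\alpha)|\,d\gamma\,d\alpha,
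\]
where $T_h$ is formed with $\chi_y$. As in the proof of Lemma~\ref{weyl}, the number of $0<|h|\leq Y$ with $D_h\geq t$ is $O(Y^nt^{1-n})$ for $t\geq1$. So $\sum_{h\neq0}D_h^{s+2}\ll Y^n$. Lemma~\ref{pairs} now gives
\[
\sum_x\chi(x/R)|\Theta(x)|^2\ll Y^nR^{n-ks}\big(1+\cE/W\big).
\]
Since $r^{n-s}R^{n-ks}=m^{n-s}\cE$, inserting this in \eqref{cheb} proves \eqref{goal}.
\end{proof}

\end{document}
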